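\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{absatz}[thm]{}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Rig}{\operatorname{Rig}}
\newcommand{\Quo}{\operatorname{Quo}}
\newcommand{\NO}{\mathcal N}
\begin{document}
\noindent Th\'eorie des groupes/{\it Group theory}
\bigskip

\noindent{\Large\bf Extreme amenability without approximation}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small{\bf Abstract} --- \sl The theorem of Giordano and Pestov that the
automorphism group of a Lebesgue space is extremely amenable amounts to an
approximate Ramsey property of measurable partitions. We prove the exact
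property, answering a question of Kechris, Soki\'c and Todorcevic. More
precisely, the naturally ordered finite measure algebras with values in a
dense subgroup $D\ni1$ of $\R$ form a Ramsey class if and only if $D$ is
divisible. In particular the dyadic class is not Ramsey. For divisible $D$
we compute the corresponding universal minimal flow, and for the other
countable $D$ we show that it is not metrizable. We also deduce that finite
ordered Euclidean simplices form a Ramsey class.}
\bigskip

\noindent{\large\bf Moyennabilit\'e extr\^eme sans approximation}
\medskip

{\small{\bf R\'esum\'e} --- \it Nous d\'emontrons la propri\'et\'e de Ramsey
exacte dont le th\'eor\`eme de Giordano et Pestov sur les automorphismes d'un
espace de Lebesgue est la forme approch\'ee. Pour les mesures \`a valeurs dans
un sous-groupe dense $D\ni1$ de $\R$, elle a lieu si et seulement si $D$ est
divisible.}

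\subsection*{Version fran\c caise abr\'eg\'ee}
Soit $D$ un sous-groupe dense de $\R$ contenant $1$.
\smallskip

\noindent{\bf Th\'eor\`eme.} --- {\it Les alg\`ebres de mesure finies \`a
valeurs dans $D$, munies d'un ordre naturel, forment une classe de Ramsey si et
seulement si $D$ est divisible.}
\smallskip

La partie positive repose sur un th\'eor\`eme du type Hales--Jewett pour toute
action transitive d'un groupe fini, dans lequel la proportion des coordonn\'ees
variables est prescrite.
\smallskip

\noindent{\bf Th\'eor\`eme.} --- {\it Munissons le groupe des automorphismes
d'un espace de Lebesgue de la topologie de la convergence simple sur
l'alg\`ebre de mesure discr\`ete. Son flot minimal universel est l'espace des
ordres naturels. En revanche, celui du groupe des hom\'eomorphismes de
$\{0,1\}^{\mathbb N}$ pr\'eservant la mesure de Haar n'est pas m\'etrisable.}
\smallskip

\noindent{\bf Th\'eor\`eme.} --- {\it Les simplexes euclidiens finis
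ordonn\'es forment une classe de Ramsey.}
\medskip

\noindent\rule{5cm}{.4pt}

\section{Introduction}

A topological group is {\it extremely amenable} when its universal minimal
flow is a single point. Most known examples come from two sources.
Concentration of measure gave the unitary group of $\ell^2$ (Gromov and Milman
\cite{GM}) and the group $\Aut(\Omega,\mu)$ of automorphisms of a non-atomic
Lebesgue probability space, with the weak topology (Giordano and Pestov
\cite{GP,GP2}). Structural Ramsey theory gives automorphism groups of
countable structures \cite{KPT}. The first method leads to Ramsey theorems
that are only approximate. Suppose that $k$ divides $m$ and that the partitions
of $\Omega$ into $k$ sets of equal measure are finitely coloured. By
\cite{GP}, for each $\e>0$ there is a partition into $m$ sets of equal measure
whose coarsenings of this kind all lie within $\e$ of one colour class.

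Kechris, Soki\'c and Todorcevic \cite[Problem 7.3]{KST} asked for the exact
statement, with $\e=0$, in a finite form that they called the homogeneous dual
Ramsey theorem. They studied it together with the Ramsey property of naturally
ordered dyadic measure algebras. An affirmative answer is claimed in the
preprint \cite{Mi}, which we do not use; the later survey \cite{HK} records
both statements as open.

We settle the question for every dense group $D$ of values of the measure: the
exact Ramsey property holds precisely when $D$ is divisible
(Theorem~\ref{main}). So the homogeneous dual Ramsey theorem is true and the
dyadic statement is false, although the two have been regarded as equivalent.
As a consequence we find the universal minimal flow of $\Aut(\Omega,\mu)$ for
a much finer topology than the weak one (Theorem~\ref{flow}), and the fixed
point theorem of \cite{GP} becomes a corollary. Our method does not give the
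L\'evy property proved in \cite{GP}. In the last section we answer a question
of Nguyen Van Th\'e \cite{NVT} on Euclidean metric spaces.

The combinatorial core is Theorem~\ref{lines}, a Hales--Jewett theorem for an
arbitrary transitive action of a finite group in which the variable
coordinates may fill almost the whole word. It contains the Block Sets
Conjecture of Leader, Russell and Walters \cite{LRW}. For solvable groups such
a theorem is due to P\'alv\"olgyi \cite{Pa}, who built on K\v r\'\i\v z
\cite{Kr}. The tools of \S1 are adapted from these two papers. Without a
solvability assumption, transitive Euclidean sets were recently shown to be
Ramsey in \cite{OA} (see also the announcement in \cite{Pa2}). From \cite{OA}
we take the idea of comparing two words with equal values and different
weights, obtained by averaging over permutations and then making corrections.
That proof does not control the length of the constant part of a word, whereas
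in the end we can afford no constant part at all. The new steps are the
construction of such a pair of words with an arbitrarily small constant part
added (Lemma~\ref{exchange}), its amplification by tensor powers, the
absorption of the remaining constants, and the obstruction for non-divisible
$D$.

We write $[n]=\{1,\dots,n\}$.

\section{Tame relations}

\begin{defin}
Let $\Sigma$ be a finite non-empty alphabet and $\lambda\in(0,1)$ a rational
number. A {\it $\lambda$-frame} of length $n$ is a word
$w\in(\Sigma\sqcup\{x_1,\dots,x_M\})^n$ in which each variable $x_i$ occurs
exactly $\lambda n/M$ times. Substituting $u\in\Sigma^M$ for the variables
gives $w(u)\in\Sigma^n$. A binary relation $E$ on $\Sigma^M$ is {\it tame} if
for all $r$ and $\lambda$ there is an $n$ such that every $r$-colouring $c$ of
$\Sigma^n$ admits a $\lambda$-frame $w$ with $c(w(u))=c(w(v))$ whenever $uEv$.
\end{defin}

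\begin{absatz}{\it Remarks.}\label{rem}
One may replace $n$ by any multiple, by restricting $c$ to words obtained by
repeating each letter. Repeating letters and then appending a constant word
lowers $\lambda$ to any smaller rational value, so it suffices to treat values
of $\lambda$ arbitrarily close to $1$. Equality is tame. If $E$ is tame, so is
the equivalence relation that it generates, and so is its image under any map
of alphabets $\Sigma\to\Sigma'$.
\end{absatz}

\begin{lemma}\label{rows}
Let $E$ be a tame equivalence relation on $\Sigma^M$. For all $N,r,\lambda$
there is an $n$ such that every $r$-colouring $c$ of $(\Sigma^n)^N$ admits
$\lambda$-frames $w_1,\dots,w_N$ of length $n$ for which
$c(w_1(u_1),\dots,w_N(u_N))$ depends only on the $E$-classes of the $u_i$.
\end{lemma}

\begin{proof}
Choose $n_N,\dots,n_1$ in this order, $n_i$ being a length given by tameness
for $r^{e_i}$ colours, where $e_i=|\Sigma|^{(i-1)M+n_{i+1}+\dots+n_N}$. Given
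a colouring of $\prod_i\Sigma^{n_i}$, choose $w_1,\dots,w_N$ in this order. To
find $w_i$, colour $y\in\Sigma^{n_i}$ by the list of colours of all the words
\[(w_1(u_1),\dots,w_{i-1}(u_{i-1}),y,y_{i+1},\dots,y_N).\]
Each $u_i$ can then be changed within its class, whatever the other arguments
are. Finally take for $n$ a common multiple of the $n_i$, and repeat letters.
\end{proof}

\begin{lemma}\label{comp}
Let $E$ be a tame equivalence relation on $\Sigma^M$ and $F$ a tame
equivalence relation on $(\Sigma^M/E)^N$. Relate the words $u_1\cdots u_N$ and
$v_1\cdots v_N$ of $\Sigma^{MN}$ when their sequences of $E$-classes are
$F$-related. This equivalence relation is tame.
\end{lemma}

\begin{proof}
Let $N'$ be a length for $F,r,\lambda$, and apply Lemma~\ref{rows} with $N'$
rows. The frames $w_1,\dots,w_{N'}$ induce an $r$-colouring of
$(\Sigma^M/E)^{N'}$. Let $z$ be a $\lambda$-frame for this colouring and $F$,
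with variables $y_1,\dots,y_N$. If $z_j$ is a class, substitute a
representative of it into $w_j$. If $z_j=y_i$, rename the variables of $w_j$
as $x_{i1},\dots,x_{iM}$. The concatenation of the resulting words is a
$\lambda^2$-frame with the required property.
\end{proof}

The next lemma is a weak form of the Kneser-shift theorem of \cite{Pa}. We
derive it from Ramsey's theorem and a Rokhlin tower.

\begin{lemma}\label{shift}
For $b\in\Sigma$ and $M\geq2$, the {\em shift with background $b$}, which
consists of the pairs $(bu,ub)$, $u\in\Sigma^{M-1}$, is tame.
\end{lemma}

\begin{proof}
Let $B\subseteq[q]^\ell$ be the set of words that contain the letter $1$ and
whose first $1$ stands at a position divisible by $M$. Its density is
\[\beta=\sum_{1\leq i\leq\ell/M}q^{-1}(1-q^{-1})^{iM-1}.\]
Taking $q$ and then $\ell$ large, we make $M\beta<1$ as close to $1$ as we
wish. For a sequence $I=(i_1<\dots<i_h)$ in $[L]$ and $j\leq h-\ell+1$, put
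\[B_j(I)=\{\omega\in[q]^L:(\omega_{i_j},\dots,\omega_{i_{j+\ell-1}})\in B\}.\]
If $0<d<M$, then $B_j(I)$ and $B_{j+d}(I)$ are disjoint: on $B_j(I)$, moving
the window by $d$ places decreases the position of the first $1$ by $d$.

Use $[q]^L$ as the set of coordinates, and let $c$ be an $r$-colouring of the
words. For $I$ of length $\ell+M-2$ and $u\in\Sigma^{M-1}$, let $y(I,u)$ be
the word equal to $u_j$ on $B_j(I)$ and to $b$ elsewhere. Colour $I$ by the
function $u\mapsto c(y(I,u))$. For $L$ large, Ramsey's theorem gives an $I$ of
length $\ell+M-1$ whose initial and final segments $I',I''$ of length
$\ell+M-2$ have the same colour. Let $w$ equal $x_j$ on $B_j(I)$, $j\in[M]$,
and $b$ elsewhere. This is an $M\beta$-frame with $w(ub)=y(I',u)$ and
$w(bu)=y(I'',u)$.
\end{proof}

\begin{lemma}\label{flip}
The {\em flip}, which consists of all pairs $(ab,ba)$ in $\Sigma^2$, is tame.
\end{lemma}

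\begin{proof}
We add the pairs one at a time. Let $E$ be a tame equivalence relation
generated by some of them, and let $(ab,ba)$ be another. Apply
Lemma~\ref{comp} to $E$ and to the equivalence relation on $(\Sigma^2/E)^2$
generated by the shift whose background is the class of $ab$. In a frame for
the resulting relation on $\Sigma^4$, replace the four variables by
$x_1,x_2,x_2,x_1$. The new frame works for $E$. It also works for $(ab,ba)$,
because the shift relates $(ab)(ba)$ to $(ba)(ab)$.
\end{proof}

\section{Actions of finite groups}

Let a finite group $\Gamma$ act transitively on a finite set $A$, and put
$R=A\sqcup\Gamma$. A {\it line} of length $n$ is a word $z\in R^n$. Its
{\it point} $z(a)\in A^n$, for $a\in A$, is obtained by replacing each entry
$\gamma\in\Gamma$ with $\gamma a$. Its {\it weight} $|z|$ is the number of
entries in $\Gamma$, and its {\it density} is $|z|/n$. A line is
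{\it monochromatic} if all its points have the same colour. It is
{\it uniform} if the elements of $\Gamma$ occur in it equally often, and the
elements of $A$ occur equally often too.

\begin{thm}\label{lines}
For every $r$ and every rational $t\in(0,1)$ there is an $n$ such that each
$r$-colouring of $A^n$ has a monochromatic uniform line of density $t$.
\end{thm}

Uniformity costs nothing. If $z$ is monochromatic for the colouring
$x\mapsto c((\gamma x)_{\gamma\in\Gamma})$, then
$(\gamma z)_{\gamma\in\Gamma}$ is a uniform line of the same density,
monochromatic for $c$. A uniform line of density $t$ is a $t$-frame with
variables indexed by $\Gamma$. Hence the theorem implies:
\begin{equation}\label{orbit}
\text{the relation on $A^\Gamma$ identifying the words
$(\gamma a)_{\gamma\in\Gamma}$, $a\in A$, is tame.}
\end{equation}

We argue by induction on $|A|$. The case $|A|=1$ is trivial. So let
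$|A|\geq2$, and assume the theorem for transitive actions on smaller sets.

\begin{lemma}\label{exchange}
There are an $M$, a tame equivalence relation $E$ on $A^M$, and lines
$U,V\in R^M$ such that $|U|>|V|$ and $U(a)\,E\,V(a)$ for all $a\in A$.
\end{lemma}

\begin{proof}
A {\it stage} is a tame equivalence relation $E$ on some $A^M$. Its
{\it letters} are the elements of $\Sigma=A^M/E$, and its lines are the
elements of $R^M$. Within this proof the {\it value} $C(a)$ of a line is the
class of its point. We put $A^+=A\sqcup\{\infty\}$ and $C(\infty)=|C|$. Each
letter $u$ is the value at all $a\in A$ of a {\it constant} line of weight
$0$, also denoted by $u$. Multiplying the entries of $C$ that lie in $\Gamma$
by $\gamma$ on the right gives the {\it translate} $C\gamma$, which has the
same weight and satisfies $(C\gamma)(a)=C(\gamma a)$.

By Lemma~\ref{comp}, a tame relation $F$ on $\Sigma^N$ gives a new stage. Its
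letters are {\it brackets} $[u_1,\dots,u_N]$, and $F$-related sequences have
equal brackets. The concatenation $[C_1,\dots,C_N]$ of old lines is a new
line. Its value at $a\in A$ is $[C_1(a),\dots,C_N(a)]$, and its weight is
$\sum_i|C_i|$. A {\it descendant} of a line is obtained by repeating the
following operation: replace the line by a bracket whose entries are constants
and at least one translate of it. Descendants of a line of positive weight
have positive weight.

Let $s\in A$ and $B\subseteq A^+\setminus\{s\}$. Letters $u,v$ are
{\it $(s,B)$-adjacent} if there are lines $C,D$ that agree on $B$ and satisfy
$C(s)=u$, $D(s)=v$. This relation is reflexive and symmetric. Concatenating
lines shows that
\begin{equation}\label{entrywise}
\text{if $u_i,v_i$ are adjacent for all $i$, so are $[u_1,\dots,u_N]$ and
$[v_1,\dots,v_N]$.}
\end{equation}
Call a line $U$ {\it $(s,B)$-connected} if any two of its values $U(a)$,
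$a\in A$, are joined by a chain of $(s,B)$-adjacent letters. Call it
{\it $(s,B)$-complete} if any two of them are $(s,B)$-adjacent. By
\eqref{entrywise}, both properties pass to descendants.

\smallskip
{\it Step 1. An $(s,B)$-connected line $U$ has an $(s,B)$-complete
descendant.}

Fix $a,a'\in A$ and a chain $U(a)=u_0,u_1,\dots,u_N=U(a')$ with $N\geq2$. Let
$C_j,D_j$ agree on $B$ and satisfy $C_j(s)=u_{j-1}$, $D_j(s)=u_j$. Use the
shift with background $u_N$, and put $U'=[U,u_1,\dots,u_{N-1}]$. Then
\begin{align*}
U'(a)&=[u_0,\dots,u_{N-1}]=[C_1,\dots,C_N](s),\\
U'(a')&=[u_N,u_1,\dots,u_{N-1}]=[u_1,\dots,u_N]=[D_1,\dots,D_N](s).
\end{align*}
So these two values are adjacent. Pairs of values that were adjacent remain
so, by \eqref{entrywise}. Repeat for every pair $a,a'$.

\smallskip
{\it Step 2. If $f\in A\setminus\{s\}$, every line $U$ has an
$(s,\{f\})$-connected descendant.}

Let $\bar A$ be the quotient of $A$ by the equivalence relation generated by
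the pairs $(\gamma f,\gamma s)$, $\gamma\in\Gamma$. Then $\Gamma$ acts
transitively on $\bar A$, and $|\bar A|<|A|$. The line $U\gamma$ and the
constant $U(\gamma f)$ agree at $f$, so $U(\gamma s)$ and $U(\gamma f)$ are
$(s,\{f\})$-adjacent. Let $\sigma(\bar a)$ be the value of $U$ at a chosen
representative of $\bar a\in\bar A$. Then each $U(a)$ is joined to
$\sigma(\bar a)$ by a chain.

By the inductive hypothesis, \eqref{orbit} and \ref{rem}, the relation on
$\Sigma^\Gamma$ identifying all the words $(\sigma(\gamma\bar a))_\gamma$ is
tame. Use it to form $U'=[U\gamma]_{\gamma\in\Gamma}$. By \eqref{entrywise},
$U'(a)=[U(\gamma a)]_\gamma$ is joined to $[\sigma(\gamma\bar a)]_\gamma$,
which does not depend on $a$.

\smallskip
{\it Step 3. If $U$ is both $(s,B_1)$-complete and $(s,B_2)$-complete, it has
an $(s,B_1\cup B_2)$-connected descendant.}

Let $T=\{U(a):a\in A\}$, fix $o\in T$, and order $\Gamma$ arbitrarily. Form
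brackets $\langle y\rangle$, $y\in\Sigma^\Gamma$, using the shift with
background $o$. If $y$ has only one entry different from $o$, then
$\langle y\rangle$ does not depend on the position of that entry. Next form
binary brackets using the flip, and write
$\{y,z\}=[\langle y\rangle,\langle z\rangle]$.

Let $y,z\in T^\Gamma$, and let $y',z'$ be obtained by exchanging $y_\gamma$
with $z_\gamma$ for a single $\gamma$. We claim that $\{y,z\}$ and $\{y',z'\}$
are $(s,B_1\cup B_2)$-adjacent. For each $\delta\in\Gamma$ choose lines
$C_\delta,D_\delta$ with values $y_\delta,z_\delta$ at $s$, which agree on
$B_1$ if $\delta=\gamma$ and on $B_2$ otherwise. Compare the line
$[\langle C_\delta\rangle_\delta,\langle D_\delta\rangle_\delta]$ with the
line obtained from it by exchanging $C_\gamma$ and $D_\gamma$. Their weights
are equal. At a point of $B_1\cap A$ the exchange changes nothing. At a point
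of $B_2\cap A$ it swaps the two halves, which does not change the outer
bracket. This proves the claim.

Let $\mathbf o=(o,\dots,o)$, and start from $\{y,\mathbf o\}$. Make an
exchange at $\gamma$, then at $\delta\neq\gamma$, then at $\gamma$ again.
Between these exchanges the right half has at most one entry different from
$o$, and we move that entry to the position of the next exchange. The result
is $\{y',\mathbf o\}$, where $y'$ is $y$ with $y_\gamma$ and $y_\delta$
transposed. Thus $\{y,\mathbf o\}$ is joined to $\{y',\mathbf o\}$ for every
rearrangement $y'$ of $y$. By transitivity of the action, the words
$(U(\gamma a))_\gamma$, $a\in A$, are rearrangements of each other. So
$[\langle U\gamma\rangle_\gamma,\langle\mathbf o\rangle]$ is the required
descendant.

\smallskip
{\it Step 4. Conclusion.}

Start with equality on $A^1$ and the line whose only entry is the identity of
$\Gamma$. It is $(s,\{\infty\})$-complete for every $s$, because constants
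have weight $0$. Steps 1--3 give a descendant $U$ that is
$(s,A^+\setminus\{s\})$-complete for every $s\in A$. Let $V$ be the constant
$U(a_0)$, for some $a_0\in A$. Then
\begin{equation}\label{inv}
|U|>|V|,\quad\text{and $U(s),V(s)$ are $(s,A^+\setminus\{s\})$-adjacent for
all $s\in A$.}
\end{equation}
Fix $s$, and choose $C,D$ that agree on $A^+\setminus\{s\}$ and satisfy
$C(s)=U(s)$, $D(s)=V(s)$. Using the flip, replace $U,V$ by $[U,D]$, $[V,C]$.
The new lines agree at $s$, and the difference of their weights is unchanged.
At $a\neq s$ their values are $[U(a),D(a)]$ and $[V(a),D(a)]$. Hence
\eqref{inv} persists by \eqref{entrywise}, and so does agreement at $a$ if it
already held. After doing this for each $s\in A$, we have $U(a)=V(a)$ for all
$a\in A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lines}]
Fix $r$ and $t$. Say that $t'\leq t$ is {\it attained} if, for some $n$, every
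$r$-colouring of $A^n$ has a monochromatic uniform line with density in
$[t',t]$. By the Hales--Jewett theorem \cite{HJ} there is an $L$ such that
every $r$-colouring of $A^L$ has a monochromatic line of positive weight.
Repeating letters and appending constants, we multiply its density by $t$.
Hence $t_0=t/L$ is attained.

Take $M,E,U,V$ from Lemma~\ref{exchange}, and put
\[\Delta=|U|-|V|,\qquad
\kappa=\min\Bigl(\frac{t_0}{|\Gamma|},\frac{1-t}{|A|}\Bigr),\qquad
\delta=\frac{\kappa^M}{4M},\qquad\lambda=1-\delta.\]
It suffices to show that if $t'\geq t_0$ is attained, so is
$\min(t'+\delta,t)$.

Let $n$ be a length for $t'$. Apply Lemma~\ref{rows} to $E$ with $N=qn^M$
rows, indexed by $j=(h,i_1,\dots,i_M)\in[q]\times[n]^M$. The integer $q$ is
specified below. Given a colouring $c$, let $w_j$ be the resulting
$\lambda$-frames, and colour $x\in A^n$ by
\[c\bigl((w_j(x_{i_1},\dots,x_{i_M}))_j\bigr).\]
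This $r$-colouring has a monochromatic uniform line $z$ of density
$\theta\in[t',t]$. Therefore $(w_j(z_{i_1},\dots,z_{i_M}))_j$ is a
monochromatic line for $c$, of density $\lambda\theta$.

Every element of $R$ has frequency at least $\kappa$ in $z$. So in at least
$\kappa^MN$ rows the word $(z_{i_1},\dots,z_{i_M})$ equals $V$. Replace $V$ by
$U$ in $e$ of these rows. The colours of the points do not change, and the
density becomes $\lambda(\theta+e\Delta/(MN))$. This equals
$\theta'=\min(\theta+\delta,t)$ if
\[e=(\theta'/\lambda-\theta)MN/\Delta.\]
Since $0\leq\theta'/\lambda-\theta\leq\delta(1+\theta)/(1-\delta)\leq4\delta$,
we have $0\leq e\leq\kappa^MN$. As $\theta$ ranges over a finite set of
rationals, $q$ can be chosen in advance so that $e$ is always an integer.
Finally, make the line uniform as explained after the statement of the
theorem.
\end{proof}

A word over $[k]$ has {\it type} $\tau$ if each letter $a$ occurs in it with
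frequency $\tau_a$.

\begin{corol}\label{blocks}
Let $\tau$ be a probability vector on $[k]$ with $M\tau$ integral. For every
$r$ and rational $t\in(0,1)$ there is an $n$, which may be replaced by any
multiple, with the following property. Each $r$-colouring of $[k]^n$ admits a
$t$-frame $w$ in $M$ variables such that the constant part of $w$ has type
$\tau$, and all the words $w(u)$, with $u$ of type $\tau$, have the same
colour.
\end{corol}

\begin{proof}
Apply Theorem~\ref{lines} to $\Gamma=S_M$ acting on the set $A$ of words of
length $M$ and type $\tau$. In the line obtained, write out each entry from
$A$ as a word over $[k]$, and replace each entry $\gamma$ by
$x_{\gamma^{-1}(1)}\cdots x_{\gamma^{-1}(M)}$.
\end{proof}

\section{Finite measure algebras}

From now on $D$ is a dense additive subgroup of $\R$ containing $1$. A
{\it $D$-space} is a finite linearly ordered set with positive weights in $D$
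of sum $1$. Let $\Quo(Z,X)$ be the set of measure-preserving maps $Z\to X$. A
surjection $\varphi$ is {\it rigid} if
$\min\varphi^{-1}(a)<\min\varphi^{-1}(b)$ whenever $a<b$. Let $\Rig(Z,X)$ be
the set of rigid elements of $\Quo(Z,X)$. By Stone duality, $\Quo$ describes
the embeddings of finite measure algebras, and $\Rig$ the embeddings of
naturally ordered ones \cite{KPT,KST}.

\begin{thm}\label{main}
{\rm(1)} Let $D$ be divisible. For all $D$-spaces $X,Y$ and all $r$ there is a
$D$-space $Z$ such that every $r$-colouring of $\Rig(Z,X)$ is constant on
$\Rig(Y,X)\circ h$ for some $h\in\Rig(Z,Y)$.

{\rm(2)} Suppose that $pD\neq D$ for a prime $p$. Let $X$ be a $D$-space with
more than $p$ points, and let $e\geq1$. There is a $D$-space $Y$ such that,
for every $D$-space $Z$, some colouring $\Quo(Z,X)\to\Z/p^e\Z$ takes all its
$p^e$ values on $\Rig(Y,X)\circ h$ for every $h\in\Quo(Z,Y)$.
\end{thm}

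\begin{proof}[Proof of (1)]
Let $X=[k]$ and $Y=[m]$ have weight vectors $\xi$ and $\eta$. We may assume
that $\Rig(Y,X)\neq\emptyset$. Then $\e:=\min_i\eta_i\leq\min_a\xi_a$.

Suppose first that $D=\Q$. By the Graham--Rothschild theorem \cite{GR} there
is an $N$ with this property: for every $r$-colouring of the rigid surjections
$[N]\to[k]$ there is a rigid surjection $h_0:[N]\to[m]$ such that all $fh_0$,
with $f:[m]\to[k]$ a rigid surjection, have the same colour. We call the
elements of $[N]$ {\it markers}, and we shall use them to absorb the constants
of Corollary~\ref{blocks}.

List the surjections $[N]\to[k]$ as $g_1,\dots,g_J$. Choose a rational
$t\in(0,1)$ with $t^J>1-\e/2$, and put $\beta_j=t^j(1-\e/2)$. Thus
$\beta_j>1-\e$ for $0\leq j\leq J$. We define rational measures $\alpha^j$ on
$[N]$, of total mass $1-\beta_j$. Let $\alpha^0$ be uniform. Given
$\alpha^{j-1}$, the vector
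\[\tau^j=(\xi-(g_j)_*\alpha^{j-1})/\beta_{j-1}\]
is a positive rational probability vector. Obtain $\alpha^j$ from
$\alpha^{j-1}$ by adding the mass $(1-t)\beta_{j-1}\tau^j_a$ to the marker
$\min g_j^{-1}(a)$, for each $a\in[k]$. Then
\begin{equation}\label{type}
\xi-(g_j)_*\alpha^j=\beta_j\tau^j.
\end{equation}

Choose $n_J$ so that $n_J\tau^J$ is integral and all the numbers $\eta_i$ and
$\alpha^J_i$ are integer multiples of $\beta_J/n_J$. For $j=J,\dots,1$, let
$n_{j-1}$ be a length given by Corollary~\ref{blocks} for $\tau^j$, $M=n_j$,
$r$ and $t$. If $j>1$, choose it so that $n_{j-1}\tau^{j-1}$ is integral. Let
$Z_j$ consist of the markers, with weights $\alpha^j$, followed by $n_j$
{\it cells} of weight $\beta_j/n_j$. We show that $Z=Z_0$ works.

Extend the given colouring to an $r$-colouring $c_0$ of all maps $Z_0\to[k]$.
Suppose that $c_{j-1}$ has been defined on the maps $Z_{j-1}\to[k]$. Restrict
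it to the maps equal to $g_j$ on the markers. This gives a colouring of
$[k]^{n_{j-1}}$. Let $w$ be the frame provided by Corollary~\ref{blocks}, and
let $\chi(g_j)$ be the common colour. Define $\pi_j:Z_{j-1}\to Z_j$ as
follows. It fixes the markers, sends a cell where $w$ equals $x_i$ to the
$i$-th cell, and sends a cell where $w$ equals $a$ to the marker
$\min g_j^{-1}(a)$. By construction $\pi_j$ preserves measure. Put
$c_j(\varphi)=c_{j-1}(\varphi\pi_j)$.

If $\varphi\in\Quo(Z_j,X)$ equals $g_j$ on the markers, then by \eqref{type}
its restriction $u$ to the cells has type $\tau^j$. Since
$\varphi\pi_j=(g_j,w(u))$, we get $c_j(\varphi)=\chi(g_j)$. The later maps
$\pi_i$ preserve measure and fix the markers. Consequently
\[c_J(\varphi)=\chi(\varphi|_{[N]})\quad\text{for every
$\varphi\in\Quo(Z_J,X)$ that maps $[N]$ onto $[k]$.}\]
Take $h_0:[N]\to[m]$ for the colouring $\chi$. The markers have total mass
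less than $\e$. So, by the choice of $n_J$, we can distribute the cells to
extend $h_0$ to some $h_1\in\Quo(Z_J,Y)$. The map $h=h_1\pi_J\cdots\pi_1$ is
rigid, because it equals $h_0$ on an initial segment. For $f\in\Rig(Y,X)$ the
colour $c_0(fh)=c_J(fh_1)=\chi(fh_0)$ does not depend on $f$.

Now let $D$ be any divisible group, and let $W\subseteq D$ be the $\Q$-span of
the $\eta_i$. The $\Q$-linear maps $W\to\R$ that are positive at every
$\eta_i$ form an open set, which contains the inclusion $W\subseteq\R$. Choose
in this set a basis $\ell_1,\dots,\ell_d$ of $\mathrm{Hom}_\Q(W,\Q)$ whose
positive cone has the inclusion in its interior, and normalize it by
$\ell_j(1)=1$. Then $x=\sum_j\ell_j(x)\theta_j$ for all $x\in W$, where the
dual basis $\theta_1,\dots,\theta_d\in W$ consists of positive numbers with
sum $1$.

Let $X_j,Y_j$ be the $\Q$-spaces with weights $\ell_j(\xi),\ell_j(\eta)$.
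Every $f\in\Rig(Y,X)$ belongs to each $\Rig(Y_j,X_j)$. By the rational case
and the product argument of Lemma~\ref{rows}, there are $\Q$-spaces
$Z^1,\dots,Z^d$ such that every $r$-colouring of $\prod_j\Rig(Z^j,X_j)$ is
constant on $\prod_j\Rig(Y_j,X_j)\circ h_j$ for suitable
$h_j\in\Rig(Z^j,Y_j)$. Let $Z$ be the concatenation of the $Z^j$, with the
weights of $Z^j$ multiplied by $\theta_j$. A tuple in $\prod_j\Rig(Z^j,X_j)$
defines an element of $\Rig(Z,X)$, and $h=(h_1,\dots,h_d)\in\Rig(Z,Y)$ is as
required.
\end{proof}

The colouring in the next proof counts subsequences. Modular counting of a
related kind bounds block sizes from below in \cite{ILW}.

\begin{proof}[Proof of (2)]
Let $X=[k]$ have weights $\xi$, and put $L=p^e$. Let $m$ be large in terms of
$p$ and $e$. The set $D\setminus pD$ is dense in $\R$, so it contains an
$\alpha>0$ with $m\alpha<\min_a\xi_a$. The space $Y$ consists of $k$
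{\it large} points $1,\dots,k$, followed by $m$ {\it small} points of weight
$\alpha$. The weights of the large points are determined by requiring the
following {\it admissible} maps to preserve measure: they fix the large
points, send $L$ small points to each of $1,\dots,p$, and send the remaining
small points to $k$. Admissible maps belong to $\Rig(Y,X)$.

The class of $\alpha$ has order $p^e$ in $D/p^eD$, and $\Z/p^e\Z$ is injective
as a module over itself. Hence there is a homomorphism $\chi:D\to\Z/p^e\Z$
with $\chi(\alpha)=1$. For a $D$-space $Z$ with weights $\zeta$, put
\[c(\varphi)=\sum_{\substack{z_1<\dots<z_p\\ \varphi(z_a)=a\ (a\leq p)}}
\chi(\zeta_{z_1})\cdots\chi(\zeta_{z_p}).\]
Fix $h\in\Quo(Z,Y)$. For disjoint sets $T_1,\dots,T_p\subseteq Y$, let
$\nu(T_1,\dots,T_p)$ be the same sum taken over $z_1<\dots<z_p$ with
$h(z_a)\in T_a$. The function $\nu$ is additive in each argument, and
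$c(fh)=\nu(f^{-1}(1),\dots,f^{-1}(p))$. For distinct small points
$i_1,\dots,i_p$ we have
\begin{equation}\label{sum}
\sum_{\sigma\in S_p}\nu(\{i_{\sigma(1)}\},\dots,\{i_{\sigma(p)}\})
=\chi(\alpha)^p=1.
\end{equation}

Fix disjoint sets $P_1,\dots,P_p$, where $P_a$ consists of the large point $a$
and $L-1$ small points. Let $S\subseteq[p]$, and let $i_a$, $a\in S$, be
distinct small points outside these sets. Denote by $\nu_S((i_a)_{a\in S})$
the value of $\nu$ with argument $\{i_a\}$ for $a\in S$ and $P_a$ for
$a\notin S$. If $m$ is large enough, Ramsey's theorem gives a set $H$ of
$2L+p$ such points on which every $\nu_S$ depends only on the relative order
of its arguments. The same is then true of
\[F(i_1,\dots,i_p)=\nu(P_1\cup\{i_1\},\dots,P_p\cup\{i_p\})=\sum_S\nu_S.\]

Sum $F$ over the $p!$ relative orders. Each relative order of the arguments of
$\nu_S$ occurs $p!/|S|!$ times, which is a multiple of $p$ unless $S=[p]$. By
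\eqref{sum} the total is $1$ modulo $p$. Since $p$ divides $p!$, the function
$F$ is not constant modulo $p$. So there are two relative orders, differing by
a transposition of neighbouring arguments $i_a$ and $i_b$, at which the values
of $F$ differ by a unit of $\Z/p^e\Z$.

Place the points $i_{a'}$, $a'\neq a$, in $H$ according to these orders,
leaving $L$ free points of $H$ immediately before $i_b$ and $L$ immediately
after it. For $0\leq j<L$ define an admissible map $f_j$ as follows. For
$a'\in[p]\setminus\{a\}$, the fibre over $a'$ is $P_{a'}\cup\{i_{a'}\}$. The
fibre over $a$ consists of the large point $a$, together with $j$ free points
after $i_b$ and $L-j$ free points before it. By additivity in the $a$-th
argument, $c(f_jh)$ is an arithmetic progression in $j$ whose difference is a
unit. It therefore takes all $p^e$ values.
\end{proof}

\begin{corol}[Homogeneous dual Ramsey theorem]
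Let $k$ divide $m$, and let $r\geq1$. There is a multiple $n$ of $m$ with the
following property. For every $r$-colouring of the partitions of $[n]$ into
$k$ equal parts, some partition into $m$ equal parts has all its coarsenings
into $k$ equal parts of one colour. If $k=4$, $r=3$ and $m$ is a sufficiently
large power of $2$, then $n$ cannot be a power of $2$.
\end{corol}

\begin{proof}
Partitions correspond to rigid surjections, and every $\Q$-space is a rigid
image of a uniform one. So the first claim is part (1) for $D=\Q$. For the
second, use part (2) with $D=\Z[1/2]$, $p=3$ and $e=1$. The space $Y$ obtained
there is a rigid image of the uniform space $[m]$ for every large power $m$ of
$2$.
\end{proof}

\section{Automorphism groups of a Lebesgue space and of the Cantor set}

Let $\mathfrak B$ be one of the following algebras. Either $D=\R$ and
$\mathfrak B$ is the measure algebra of $(\Omega,\mu)$, or $D$ is countable
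and $\mathfrak B$ consists of the finite unions of intervals
$[x,y)\subseteq[0,1)$ with $x,y\in D$, with Lebesgue measure. Let $G_D$ be the
group of measure-preserving automorphisms of $\mathfrak B$, with the topology
of pointwise convergence on the {\it discrete} set $\mathfrak B$.

Thus $G_\R$ is $\Aut(\Omega,\mu)$ with a topology finer than the weak one. For
countable $D$, the group $G_D$ is a Polish group of measure-preserving
homeomorphisms of the Cantor set. For $D=\Z[1/2]$ it is the group of all
homeomorphisms of $\{0,1\}^{\mathbb N}$ that preserve Haar measure. In each
case, every $D$-space is realized by a finite partition in $\mathfrak B$, and
$G_D$ is transitive on the labelled partitions with given weights.

A {\it natural order} $\prec$ assigns a linear order to the atoms of each
finite partition, in such a way that the map from a partition to any of its
coarsenings is rigid. The natural orders form an inverse limit of finite sets,
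and hence a compact $G_D$-space $\NO$. Here $g{\prec}$ orders a partition $P$
as $\prec$ orders $g^{-1}P$.

\begin{lemma}\label{small}
Given ${\prec}\in\NO$ and a linear order on a finite partition $P$, there is a
$g\in G_D$, with support of arbitrarily small measure, such that $g{\prec}$
induces that order on $P$. In particular $\NO$ is minimal.
\end{lemma}

\begin{proof}
Let $P_1,\dots,P_k$ be the atoms in the given order. Take a partition into
sets of very small measure, and let $y_1\prec\dots\prec y_k$ be its first $k$
atoms. Choose $y_a'\subseteq P_a$ disjoint from $y_1,\dots,y_k$ and of the
same measure as $y_a$. Let $g$ exchange each $y_a$ with $y_a'$ and fix
everything else. In the common refinement of our small partition and
$g^{-1}P$, the sets $y_1,\dots,y_k$ are still the first $k$ atoms, and
$y_a\subseteq g^{-1}P_a$.
\end{proof}

\begin{thm}\label{flow}
If $D$ is divisible, the universal minimal flow of $G_D$ is $\NO$. If $D$ is
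countable and not divisible, the universal minimal flow of $G_D$ is not
metrizable.
\end{thm}

\begin{proof}
The first part follows the method of \cite{KPT}. We give the argument because
$\mathfrak B$ may be uncountable. Let $K$ be a compact $G_D$-space, and fix
$y\in K$ and ${\prec}\in\NO$. For a continuous $\phi:K\to\R$ and $\e>0$,
choose a finite labelled partition $P=P(\phi,\e)$ such that
$|\phi(vx)-\phi(x)|<\e$ for all $x\in K$ and all $v$ fixing the atoms of $P$.
Then $g^{-1}P$ determines $\phi(gy)$ up to $\e$. Hence the labelled partitions
$g^{-1}P$ can be finitely coloured so that equal colours of $g^{-1}P$ and
$g'^{-1}P$ imply $|\phi(gy)-\phi(g'y)|\leq3\e$.

Take finitely many pairs $(\phi,\e)$ and a finite set $F\subseteq G_D$. Let
$Y$ be a partition refining all the corresponding $g^{-1}P$, $g\in F$, ordered
by $\prec$. Apply Theorem~\ref{main}(1) successively, once for each pair and
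each ordering of its partition $P$, and realize the resulting space in
$\mathfrak B$. We obtain $h\in G_D$ such that the colour of $h^{-1}g^{-1}P$,
$g\in F$, depends only on the order that $g{\prec}$ induces on $P$. So the
point $z=hy$ satisfies, for these pairs and for $g,g'\in F$,
\[|\phi(gz)-\phi(g'z)|\leq3\e\quad\text{whenever $g{\prec}$ and $g'{\prec}$
agree on $P(\phi,\e)$.}\]
By compactness, a single $z\in K$ satisfies this for all $\phi,\e,g,g'$. The
map $g{\prec}\mapsto gz$ is then well defined and uniformly continuous. By
Lemma~\ref{small} it extends to a continuous equivariant map $\NO\to K$. Since
$\NO$ is minimal, it is the universal minimal flow.

For the second part we use a theorem of Zucker \cite[Theorem 8.7]{Zu}. If the
automorphism group of a Fra\"\i ss\'e structure has a metrizable universal
minimal flow, then each finite substructure $X$ has finite Ramsey degree. This
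means that there is a $d$ such that, for all $Y$ and $r$, some $Z$ has the
following property: every $r$-colouring of the embeddings of $X$ in $Z$ takes
at most $d$ values inside some copy of $Y$. Theorem~\ref{main}(2), with
$p^e>d$, shows that this fails for $\mathfrak B$.
\end{proof}

\begin{corol}[Giordano--Pestov \cite{GP}]
With the weak topology, $\Aut(\Omega,\mu)$ is extremely amenable.
\end{corol}

\begin{proof}
A compact space $K$ on which this group acts continuously is also a
$G_\R$-space. So there is a continuous equivariant map $\psi:\NO\to K$. Let
${\prec},{\prec'}\in\NO$. By Lemma~\ref{small} there is a net $g_i$, tending
weakly to the identity, with $g_i{\prec}\to{\prec'}$. Then
$\psi(\prec')=\lim g_i\psi(\prec)=\psi(\prec)$. Thus $\psi$ is constant, and
its value is a fixed point.
\end{proof}

\section{Finite subsets of Hilbert space}

We end with an exact counterpart, for linearly independent configurations, of
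the theorem of Gromov and Milman. Both of the following classes were proposed
by Nguyen Van Th\'e \cite{NVT}. Embeddings are increasing isometric maps.

\begin{thm}
The finite ordered linearly independent subsets of the unit sphere of real
$\ell^2$ form a Ramsey class. So do the finite ordered affinely independent
subsets of $\ell^2$. Both statements remain true if distances are restricted
to a dense subset of $(0,\infty)$.
\end{thm}

\begin{proof}
Let $Y=(y_1,\dots,y_m)$ be a linearly independent sequence of unit vectors,
let $X$ be a subsequence of length $k$, and let $r\geq1$. Let $\xi$ be a
standard Gaussian variable. Choose a step function $\phi$, with finite set of
values $S$, such that $\|\phi(\xi)-\xi\|_2<\e$ and $\|\phi(\xi)\|_2^2=1-\e'$
with $\e'>0$, each value being taken with positive probability. For standard
Gaussians $\xi,\xi'$ with correlation $\rho$, put
$\psi(\rho)=\mathbb E\,\phi(\xi)\phi(\xi')$. The function $\psi$ is
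continuous, and $|\psi(\rho)-\rho|\leq2\e$. Take $\e$ small. For each value
$g$ of the products $\langle y_i,y_j\rangle$, $i\neq j$, we can then fix
$\rho(g)$ within $2\e$ of $g$ with $\psi(\rho(g))=g$. Moreover, there is a
non-degenerate Gaussian vector $(\xi_1,\dots,\xi_m)$ with unit variances and
correlations $\rho(\langle y_i,y_j\rangle)$.

Order $S^m$ lexicographically and give it the law of $(\phi(\xi_i))_i$. This
is an $\R$-space $Y^\sharp$. Define $X^\sharp$ on $S^k$ in the same way, with
the same $\phi$ and $\rho$. For every copy of $X$ in $Y$, the corresponding
coordinate projection belongs to $\Rig(Y^\sharp,X^\sharp)$. Let $Z$ be given
by Theorem~\ref{main}(1) for $X^\sharp,Y^\sharp,r$. Let $C$ be the
lexicographically ordered set of functions $v:Z\to S$ that have the law of
$\phi(\xi)$. Represent $v\in C$ by
\[v\oplus\sqrt{\e'}\,e_v\in L^2(Z)\oplus\ell^2(C).\]
These are linearly independent unit vectors.

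Let $f=(f_1,\dots,f_k)\in\Rig(Z,X^\sharp)$. The vectors representing the $f_i$
have the same inner products as $X$. They also increase with $i$. Indeed, for
$i<j$ the first point $s\in S^k$ with $s_i\neq s_j$ has $s_i<s_j$, and by
rigidity the first point of $Z$ where $f_i\neq f_j$ is mapped to $s$. So $f$
defines a copy of $X$ in $C$. Likewise each $h\in\Rig(Z,Y^\sharp)$ defines a
copy of $Y$. A colouring of the copies of $X$ in $C$ therefore colours
$\Rig(Z,X^\sharp)$, and the map $h$ from Theorem~\ref{main} gives a copy of
$Y$ in which all copies of $X$ have the same colour.

If $Y$ is affinely independent, with distances $d_{ij}$, the form
$-\sum a_ia_jd_{ij}^2$ is positive definite on the hyperplane $\sum a_i=0$.
Hence the matrix $(1-d_{ij}^2/(2T^2))$ is positive definite for large $T$.
Thus $Y/T$ is isometric to a linearly independent set of unit vectors, and the
first case applies. Finally, independence is an open condition on the
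distances. So the distances in $C$ that lie outside a given dense set can be
perturbed into it, and this leaves all the existing copies of $X$ and $Y$
intact.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{GP} T. Giordano, V. Pestov, Some extremely amenable groups,
C. R. Acad. Sci. Paris, Ser. I 334 (2002), 273--278.
\bibitem{GP2} T. Giordano, V. Pestov, Some extremely amenable groups related
to operator algebras and ergodic theory, J. Inst. Math. Jussieu 6 (2007),
279--315.
\bibitem{GR} R. L. Graham, B. L. Rothschild, Ramsey's theorem for
$n$-parameter sets, Trans. Amer. Math. Soc. 159 (1971), 257--292.
\bibitem{GM} M. Gromov, V. D. Milman, A topological application of the
isoperimetric inequality, Amer. J. Math. 105 (1983), 843--854.
\bibitem{HJ} A. W. Hales, R. I. Jewett, Regularity and positional games,
Trans. Amer. Math. Soc. 106 (1963), 222--229.
\bibitem{HK} J. Hubi\v cka, M. Kone\v cn\'y, Twenty years of Ne\v set\v ril's
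classification programme of Ramsey classes, arXiv:2501.17293.
\bibitem{ILW} M.-R. Ivan, I. Leader, M. Walters, Block sizes in the block sets
conjecture, preprint, 2024.
\bibitem{KPT} A. S. Kechris, V. G. Pestov, S. Todorcevic, Fra\"\i ss\'e
limits, Ramsey theory, and topological dynamics of automorphism groups,
Geom. Funct. Anal. 15 (2005), 106--189.
\bibitem{KST} A. S. Kechris, M. Soki\'c, S. Todorcevic, Ramsey properties of
finite measure algebras and topological dynamics of the group of measure
preserving automorphisms: some results and an open problem, Contemp. Math. 690
(2017), 69--85.
\bibitem{Kr} I. K\v r\'\i\v z, Permutation groups in Euclidean Ramsey theory,
Proc. Amer. Math. Soc. 112 (1991), 899--907.
\bibitem{LRW} I. Leader, P. A. Russell, M. Walters, Transitive sets in
Euclidean Ramsey theory, J. Combin. Theory Ser. A 119 (2012), 382--396.
\bibitem{Mi} J. G. Mijares, Homogeneous dual Ramsey theorem, arXiv:1907.02675.
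\bibitem{NVT} L. Nguyen Van Th\'e, Structural Ramsey theory of metric spaces
and topological dynamics of isometry groups, Mem. Amer. Math. Soc. 206 (2010),
no. 968.
\bibitem{OA} OpenAI, A classification of finite Euclidean Ramsey
configurations, preprint, September 2026, {\tt github.com/openai/math}.
\bibitem{Pa} D. P\'alv\"olgyi, A nearcircumsphere-Ramsey theorem for solvable
transitive configurations, arXiv:2608.10865.
\bibitem{Pa2} D. P\'alv\"olgyi, A cyclic non-Ramsey heptagon,
arXiv:2609.23327.
\bibitem{Zu} A. Zucker, Topological dynamics of automorphism groups,
ultrafilter combinatorics, and the Generic Point Problem, Trans. Amer. Math.
Soc. 368 (2016), 6715--6740.
\end{thebibliography}
\end{document}
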